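\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}

\title{Recovering the Cayley graph from the filtration of pasts of a random walk in random scenery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the isomorphism problem for the filtrations of pasts of random walks over the trajectories of Bernoulli group actions. For wide classes of groups we prove that the metric type of the filtration determines the whole Cayley graph, or its bipartite double cover if the graph is not bipartite (Theorem~2). These classes include the groups $\Z^d$, free solvable groups, and torsion-free hyperbolic groups, with arbitrary finite symmetric generating sets. Among groups of polynomial growth, the filtration determines the asymptotic cone as a Carnot group (Theorem~3). On the other hand, if the Poisson boundary is nontrivial, then the filtration does not depend on the Bernoulli scheme (Theorem~4). For surface groups and other non-free torsion-free irreducible lattices in center-free semisimple Lie groups, we obtain a complete classification of the filtrations (Theorem~5).
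\end{abstract}

\tableofcontents

\section{Introduction: filtrations of pasts; random sceneries; the isomorphism problem}

A {\it filtration} is a decreasing sequence $\F_0\supset\F_1\supset\cdots$ of $\sigma$-fields of a Lebesgue space, or, equivalently, a decreasing sequence $\Xi=\{\xi_n\}$ of measurable partitions. Two filtrations are {\it isomorphic} if an isomorphism of the measure spaces carries one to the other term by term. A filtration is {\it $r$-adic} if almost every element of $\xi_n$ consists of $r^n$ points of equal conditional measure. Initial segments of the same length of any two $r$-adic filtrations are isomorphic, so only asymptotic properties can tell such filtrations apart.

The basic stationary examples come from groups. Color the elements of a group $G$ independently with distribution $p$, run the simple random walk with steps in a generating set $S$, and record the coloring as the walker sees it. This Markov process is the {\it random walk over the trajectories of a Bernoulli action}, or {\it random walk in random scenery}. Its pasts form an $|S|$-adic filtration $\Xi(G,S,p)$. The isomorphism problem asks {\it what this filtration remembers about $G$, $S$, and $p$}. An isomorphism is not required to commute with the time shift or to respect the steps of the walk.

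A walk of this kind, for the free group, gave Vershik's first example of an ergodic filtration that is not {\it standard}, i.e., not generated by independent variables \cite{V70,V95}. For $G=\Z$ and $S=\{\pm1\}$ one obtains the $(T,T^{-1})$ process studied by Kalikow \cite{Ka}. Heicklen and Hoffman \cite{HH} proved that its filtration is nonstandard, and Heicklen, Hoffman, and Rudolph \cite{HHR} proved that it determines the entropy of the scenery. Ball \cite{Ba} extended this to other walks on the line, and Austin \cite{Au} to the two-sided shift. For skew products over a circle rotation in place of a random walk, see the recent rigidity theorem in \cite{CV}.

For other groups the main tool has been the {\it scaled entropy} of \cite{V00}. Gorbulsky \cite{Go} and Vershik and Gorbulsky \cite{VG} found that its scaling is $n^{d/2}$ for $\Z^d$ and for nilpotent groups of weighted rank $d$ (in \cite{VG} the proofs are outlined). Thus the filtration remembers the number $d$. The subject is surveyed in \cite{V17}. As far as we know, all earlier theorems distinguishing two of these filtrations compare growth rates of entropy type.

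We show that the filtration often remembers the whole geometry of the walk. To a pair $(G,S)$ we attach an amenable subgroup, the {\it radical}, which is invisible to bounded harmonic functions and to harmonic cocycles. For arbitrary infinite groups, an isomorphism of filtrations yields a correspondence between words that preserves relations modulo the radicals (Theorem~1). When the radicals are trivial, {\it the bipartite Cayley graphs are isomorphic} (Theorem~2). For $\Z^d$ this recovers the generating set up to $GL_d(\Z)$. For instance, the walks on $\Z$ with steps $\{\pm1,\pm2\}$ and $\{\pm1,\pm4\}$ have nonisomorphic filtrations, whatever the two sceneries. For nilpotent groups we recover the graded Lie algebra, of which the weighted rank is one numerical characteristic (Theorem~3).

The scenery behaves differently: if the Poisson boundary is nontrivial, the filtration forgets $p$ completely (Theorem~4). The two phenomena together give an algebraic complete invariant for a class of groups that contains the fundamental groups of all closed hyperbolic manifolds (Theorem~5).

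The idea of the proof is as follows. An isomorphism places two walks in one filtration. Distant parts of a scenery look different in the iterated semimetric, and therefore the position of one walker determines that of the other up to a small error. A harmonic function of the second position is a martingale, and its increments show that the error must vanish locally.

We do not classify the filtrations for all groups. When the radical is infinite we do not recover the graph, and when the Poisson boundary is trivial we do not study the dependence on $p$.

\section{Trees of words, isomorphisms, and iterated semimetrics}

\subsection{The filtration of a random walk}

Throughout, $G$ is an infinite group and $S=S^{-1}$ is a finite generating set, which may contain the identity $e$. Put $r=|S|$, and write $|g|$ for the word length and $d(g,g')=|g^{-1}g'|$. The words in the alphabet $S$ form a rooted tree $S^*$ with levels $S^n$. The value of a word $u$ in $G$ is denoted by $[u]$. The same conventions apply to a second pair $(H,T)$. The letter $C$ denotes constants that may change from line to line.

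Let $(A,p)$ be a Lebesgue space that is not a single atom. The group acts on $X=(A,p)^G$ on the right by $(xg)(g')=x(gg')$. On $\Omega=X\times S^{\N}$ take the product measure $\Pb$, uniform in each factor $S$. For $\omega=(x_0;s_1,s_2,\dots)$ define $x_n$ by
$$x_{n-1}=x_ns_n .$$
Thus $x_n$ is the scenery seen at time $-n$. The filtration $\Xi(G,S,p)$ consists of the $\sigma$-fields
$$\F_n=\sigma(x_n,x_{n+1},\dots)=\sigma(x_n,s_{n+1},s_{n+2},\dots);$$
the two expressions agree because the action is essentially free. The word $w_n=s_n\cdots s_1$ is uniform on $S^n$ and independent of $\F_n$. It identifies each element of $\xi_n$ with $S^n$. The elements of $\xi_k$ inside it correspond to prefixes of length $n-k$.

We will use two simple facts. First, the $\sigma$-fields $\sigma(x_k,w_k)=\sigma(x_0,s_1,\dots,s_k)$ increase to $\F_0$. Second, if events $E_k$ decrease to a null set, then by reverse martingale convergence
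\begin{equation}\label{rev}
\lim_{k\to\infty}\lim_{n\to\infty}\Pb(E_k\mid\F_n)=0\quad\text{a.s.}
\end{equation}

\subsection{An isomorphism as a family of maps of trees}\label{iso}

For an isomorphism $\Pi:S^*\to T^*$ of rooted trees and a word $u$, define the isomorphism $\Pi^u$ by $\Pi(uw)=\Pi(u)\Pi^u(w)$. We use the same notation for trees of finite height.

\begin{definition}
A {\em coincidence} of length $j$ is a pair of words $u,v\in S^j$ with $[u]=[v]$. The {\em defect} of $\Pi$ at this coincidence is the element $[\Pi u]^{-1}[\Pi v]$ of $H$.
\end{definition}

Suppose that $\Xi(G,S,p)$ and $\Xi(H,T,q)$ are isomorphic. Then $|T|=r$. Identify the two spaces, and write $y_n,t_n$ for the sceneries and steps of the second walk. The saturation of a null set by all the $\xi_n$ is null, so we discard such a set once and for all. Each element of $\xi_n$ is now identified with both $S^n$ and $T^n$. This gives an $\F_n$-measurable isomorphism $\Pi_n$ between the trees of height $n$, with
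\begin{equation}\label{cons}
\Pi_n(s_n\cdots s_1)=t_n\cdots t_1,\qquad \Pi_{n-1}=\Pi_n^{s_n}.
\end{equation}
Any sequence of tree isomorphisms of growing heights has a {\it limit point} $\Pi:S^*\to T^*$: along a subsequence, the restrictions to each level stabilize.

\subsection{Iterated semimetrics}

Fix a measurable $\{0,1\}$-valued function $\chi$ of the color that is not $q$-a.s.\ constant, and a finite window $W\subset H$. The {\it label} of a scenery $y$ is $\ell(y)=(\chi(y(h)))_{h\in W}$. Put
$$\rho_n(y,y')=\min_\tau\ r^{-n}\,\#\{u\in T^n:\ \ell(y[u])\ne\ell(y'[\tau u])\},$$
where $\tau$ ranges over the automorphisms of the tree of height $n$. This is the $n$th Kantorovich iterate, in the sense of \cite{V95,VG}, of the discrete semimetric on labels. An automorphism matches subtrees with subtrees, so
\begin{equation}\label{rec}
\rho_{n+m}(y,y')\ge\min_{|h|,|h'|\le m}\rho_n(yh,y'h').
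\end{equation}

\section{The radical of a random walk: definition, examples}

\subsection{Harmonic functions and the definition of the radical}

A function $f$ on $G$ is {\it harmonic} if $f(g)=r^{-1}\sum_{s\in S}f(gs)$ for all $g$. A {\it cocycle} is a map $b$ from $G$ to a real Hilbert space such that $b(gg')=b(g)+U(g)b(g')$ for some orthogonal representation $U$. It satisfies $\|b(g)-b(g')\|=\|b(g^{-1}g')\|\le Cd(g,g')$, and it is harmonic exactly when $\sum_s b(s)=0$.

Let $B(G,S)$ be the set of $a\in G$ such that $f(a)=f(e)$ for all bounded harmonic $f$. Left translates of harmonic functions are harmonic, so this is a subgroup. Let $N(G,S)$ be the subgroup of those $a\in B(G,S)$ at which all harmonic cocycles vanish.

Given a subgroup $K\subset G$, write $g\equiv g'$ if there is an automorphism $\tau$ of $S^*$ such that
$$g[u]K=g'[\tau u]K\quad\text{for all }u\in S^*.$$
This equivalence relation is invariant under left translations. Hence its classes are the left cosets of a subgroup $K^\circ$. Taking the empty word shows that $K^\circ\subset K$.

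\begin{definition}
The {\em radical} of the pair $(G,S)$ is the subgroup $R(G,S)=N(G,S)^\circ$.
\end{definition}

Recall that a subgroup $K$ is {\it commensurated} if all its orbits on $G/K$ are finite.

\begin{proposition}\label{rad}
{\rm1.} The subgroups $R(G,S)\subset B(G,S)^\circ$ are amenable and commensurated.

{\rm2.} If $aS=S$, then $a\in R(G,S)$.

{\rm3.} If all defects of $\Pi:S^*\to T^*$ lie in a subgroup $K\subset H$, then they lie in $K^\circ$.
\end{proposition}

\begin{proof}
1. If $\tau$ witnesses $e\equiv a$, then $\tau^s$ witnesses $s\equiv a\tau(s)$. Thus $K^\circ S\subset SK^\circ$ for every $K$. Iterating, we see that $K^\circ$ is commensurated.

It remains to prove that $B=B(G,S)$ is amenable. Let $\bar\mu_n$ be the average of the distributions of the walk at times $0,\dots,n-1$, and let $a\in B$. Choose functions $|\varphi_n|\le1$ such that $f_n(g)=\sum_z\varphi_n(gz)\bar\mu_n(z)$ satisfies $f_n(a)-f_n(e)=\|a\bar\mu_n-\bar\mu_n\|_1$. Every pointwise limit point of the $f_n$ is bounded and harmonic, so these norms tend to zero. The images of $\bar\mu_n$ under a $B$-equivariant map $G\to B$ therefore satisfy Reiter's condition.

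2. Every harmonic function takes the same value at $a$ and $e$, so $a\in N(G,S)$. Take for $\tau$ the automorphism that replaces the first letter $s$ by the letter $a^{-1}s$.

3. If $(u,v)$ is a coincidence, then so is $(uw,vw)$ for every $w$. Hence $[\Pi u][\Pi^uw]K=[\Pi v][\Pi^vw]K$, and $\tau=\Pi^v(\Pi^u)^{-1}$ witnesses $[\Pi u]\equiv[\Pi v]$.
\end{proof}

\subsection{Groups with trivial or finite radical}\label{examples}

\begin{proposition}\label{crit}
The following assertions hold for every $S$.

{\rm1.} If all amenable commensurated subgroups of $G$ are finite, then $R(G,S)$ is finite. If $G$ is also torsion-free, then $R(G,S)$ is trivial.

{\rm2.} If for every $g\ne e$ there is a cocycle $b$ with $\lim_n\|b(g^n)\|/n>0$, then $R(G,S)$ is trivial.
\end{proposition}

\begin{proof}
The first assertion follows from Proposition~\ref{rad}. For the second we use the standard harmonic projection (see, e.g., \cite{Oz}). The cocycles of a given representation $U$ form a Hilbert space with squared norm $\sum_s\|b(s)\|^2$. Since
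$$\sum_s\langle b(s),U(s)\eta-\eta\rangle=-2\Big\langle\sum_sb(s),\eta\Big\rangle,$$
the harmonic cocycles are the orthogonal complement of the coboundaries. By the mean ergodic theorem, $\lim b(g^n)/n$ is the projection of $b(g)$ to the fixed vectors of $U(g)$. This is a continuous linear function of $b$ that vanishes on coboundaries. Hence it is nonzero on the harmonic component of $b$, and $g\notin N(G,S)$.
\end{proof}

By \cite[Theorem 1.4]{BFS}, the first condition holds for acylindrically hyperbolic groups (in particular, nonelementary hyperbolic groups), for linear groups whose amenable normal subgroups are finite, and for groups with a nonzero $\ell^2$-Betti number.

The second condition holds for $\Z^d$, and it passes to subgroups and direct products. It holds for $\Z\wr\Z^d$: use the projection to $\Z^d$ and the lamp configuration in $\ell^2(\Z^d)$. It also holds for the free solvable groups $F/F^{(k)}$. Indeed, for $0\le i<k$ assign to a word the $1$-chain that it traces in the Cayley graph of $F/F^{(i)}$. This cocycle, with values in $\ell^2$ of the edges, is additive on $F^{(i)}$. It vanishes exactly on $F^{(i+1)}$, because $F^{(i)}$ is the fundamental group of that graph.

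\subsection{The bipartite Cayley graph and the even subgroup}

Let $\widetilde G$ be the subgroup of $G\times\Z/2$ generated by $S\times\{1\}$. We identify this generating set with $S$.

\begin{definition}
The {\em bipartite Cayley graph} $\Gamma(G,S)$ is the Cayley graph of $\widetilde G$ with respect to $S\times\{1\}$.
\end{definition}

If all relations among the generators have even length, this is the ordinary Cayley graph. Otherwise it is its bipartite double cover. The values of words of even length form a subgroup $G^+$ of index at most $2$ in $G$. It acts simply transitively on each of the two parts of $\Gamma(G,S)$.

\begin{proposition}\label{exact}
Suppose that $R(H,T)$ is trivial and all defects of $\Pi:S^*\to T^*$ are trivial. Then $\Pi$ is the map on paths induced by a covering $\phi:\Gamma(G,S)\to\Gamma(H,T)$ with $\phi(e)=e$. If the defects of $\Pi^{-1}$ are also trivial, then $\phi$ is an isomorphism.
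\end{proposition}

\begin{proof}
The formula $\phi_n([u])=[\Pi u]$, $u\in S^n$, defines a map on the products of $n$ generators. If $g$ is such a product, then $\phi_{n+1}$ maps $gS$ bijectively onto $\phi_n(g)T$. Since $g=(gs)s^{-1}$, we have $\phi_{n+2}(g)\in\phi_{n+1}(gs)T$ for every $s$. Therefore $\phi_n(g)T=\phi_{n+2}(g)T$, and Proposition~\ref{rad}.2 gives $\phi_{n+2}(g)=\phi_n(g)$. Thus $\phi(g,n\bmod2)=(\phi_n(g),n\bmod2)$ is well defined and is a covering. If $\Pi^{-1}$ has trivial defects, every $\phi_n$ is injective.
\end{proof}

\begin{definition}
Pairs $(G,S)$ and $(H,T)$ are {\em evenly isomorphic} if there are a bijection $\sigma:S\to T$ and an isomorphism $\theta:G^+\to H^+$ such that $\theta(ss'^{-1})=\sigma(s)\sigma(s')^{-1}$ for all $s,s'\in S$.
\end{definition}

For example, the free group of rank $2$ and the free product of four groups of order $2$, with their usual generators, are evenly isomorphic. The next proposition explains why parity enters our theorems.

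\begin{proposition}\label{even}
If $(G,S)$ and $(H,T)$ are evenly isomorphic and $p,q$ have no atoms, then $\Xi(G,S,p)$ and $\Xi(H,T,q)$ are isomorphic.
\end{proposition}

\begin{proof}
The actions of $G^+$ and $H^+$ on sceneries are Bernoulli actions with atomless bases. So there is an isomorphism $J_0$ of the spaces of sceneries with $J_0(xg)=J_0(x)\theta(g)$ for $g\in G^+$. The isomorphism $J_1(x)=J_0(xs^{-1})\sigma(s)$ does not depend on $s\in S$, and
$$J_1(xs)=J_0(x)\sigma(s),\qquad J_0(xs)=J_1(x)\sigma(s^{-1})^{-1}.$$
Hence $y_n=J_{n\bmod2}(x_n)$ is the Markov process of $(H,T,q)$, and it generates the same filtration as $x_n$.
\end{proof}

\section{Rigidity and classification of filtrations generated by random walks}

\subsection{What the filtration determines}

\begin{theorem}\label{T1}
Let $G,H$ be arbitrary infinite finitely generated groups. If $\Xi(G,S,p)\cong\Xi(H,T,q)$, then there is an isomorphism $\Pi:S^*\to T^*$ such that all defects of $\Pi$ lie in $R(H,T)$ and all defects of $\Pi^{-1}$ lie in $R(G,S)$.
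\end{theorem}

For the groups of \S\,\ref{examples} this has the following geometric meaning.

\begin{theorem}\label{T2}
Suppose that $\Xi(G,S,p)\cong\Xi(H,T,q)$.

{\rm1.} If both radicals are trivial, then the graphs $\Gamma(G,S)$ and $\Gamma(H,T)$ are isomorphic. If only $R(H,T)$ is assumed trivial, then the first graph covers the second.

{\rm2.} If both radicals are finite, then there is a quasi-isometry $G\to H$ that changes distances by at most an additive constant.
\end{theorem}

\begin{corollary}\label{C1}
If $\Xi(\Z^d,S,p)\cong\Xi(\Z^{d'},T,q)$, then $d=d'$ and $T=MS$ for some $M\in GL_d(\Z)$.
\end{corollary}

The asymptotic cone $G_\infty$ of a group of polynomial growth is a Carnot group \cite{P83}. For nilpotent $G$, its Lie algebra is the real graded Lie algebra of the lower central series.

\begin{theorem}\label{T3}
If $G$ and $H$ have polynomial growth and $\Xi(G,S,p)\cong\Xi(H,T,q)$, then the Carnot groups $G_\infty$ and $H_\infty$ are isomorphic.
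\end{theorem}

For example, $\Z^4$ and the discrete Heisenberg group both have weighted rank $4$, so the scaling of \cite{VG} does not separate them. By Theorem~\ref{T3}, their filtrations are never isomorphic.

\subsection{Classification for nonamenable groups}

\begin{theorem}\label{T4}
If $(G,S)$ has a nonconstant bounded harmonic function, in particular if $G$ is nonamenable, then the isomorphism class of $\Xi(G,S,p)$ does not depend on $(A,p)$.
\end{theorem}

\begin{theorem}\label{T5}
Suppose that $G$ and $H$ have no nontrivial amenable commensurated subgroups, and that the vertex stabilizers in the automorphism group of $\Gamma(G,S)$ are finite. Then, for any $p$ and $q$, the filtrations $\Xi(G,S,p)$ and $\Xi(H,T,q)$ are isomorphic if and only if $(G,S)$ and $(H,T)$ are evenly isomorphic.

If each of $S,T$ satisfies a relation of odd length (for instance, contains $e$), this happens if and only if some isomorphism $G\to H$ maps $S$ onto $T$.
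\end{theorem}

\begin{corollary}\label{C2}
Theorem~\ref{T5} applies, for all $S$ and $T$, whenever $G$ and $H$ are torsion-free irreducible lattices in connected center-free semisimple real Lie groups without compact factors and are not free groups.
\end{corollary}

The walk on a free group with its free generators can be recognized among all our walks.

\begin{corollary}\label{C3}
Let $H$ be free of rank $k\ge2$, and let $T$ consist of a basis and its inverses. For any $G,S,p,q$, we have $\Xi(G,S,p)\cong\Xi(H,T,q)$ if and only if $\Gamma(G,S)$ is the $2k$-regular tree.
\end{corollary}

\subsection{The basic estimates}

Call a scenery $y$ on $H$ {\it $k$-separated} if $\rho_k(y,yh)>1/2$ whenever $3k\le|h|\le k^4$. The first lemma is related to the estimates of \cite{HH} and \cite[Theorem 7]{VG}. The induction over scales goes back to \cite{Ka}. Here its step is supplied by a concentration inequality, which works on every group.

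\begin{lemma}\label{sep}
The window $W$ can be chosen so that, for all large $k$, a scenery is $k$-separated with probability at least $1-k^{-4}$.
\end{lemma}

\begin{proof}
Let $V(n)$ be the size of the ball of radius $n$ in $H$, let $\nu_n$ be the distribution of the walk after $n$ steps, and put $a_n=\sum_h\nu_n(h)^2=\nu_{2n}(e)$. We claim that
\begin{equation}\label{heat}
a_n\log^3V(n^4)\le Cn^{-1/4}.
\end{equation}
By Varopoulos' theorem \cite{VSC}, a bound $V(n)\ge cn^D$ for all $n$ implies $a_n\le Cn^{-D/2}$. We may always take $D=1$, which proves \eqref{heat} if $V$ is bounded by a polynomial. Otherwise $V(n)/n^D\to\infty$ for every $D$, by Gromov's theorem in the form of \cite{DW}. Then $D=26$ and $\log V(n^4)\le Cn^4$ give \eqref{heat}.

Let $y,y'$ be independent sceneries and $m_n=\E\rho_n(y,y')$. Changing one bit $\chi(y(h))$ or $\chi(y'(h))$ changes $\rho_n$ by at most $\nu_n(hW^{-1})$. The sum of the squares of these bounds, over both sceneries, is at most $2|W|^2a_n$. The bounded differences inequality \cite{Mc} gives
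\begin{equation}\label{conc}
\E\exp\big(\lambda(m_n-\rho_n(y,y'))\big)\le\exp(\lambda^2|W|^2a_n/4),\qquad\lambda>0 .
\end{equation}
Every pair $(yh,y'h')$ has the same distribution as $(y,y')$. By \eqref{conc} and Jensen's inequality, the expected maximum of $m_n-\rho_n(yh,y'h')$ over $|h|,|h'|\le n$ is at most $\lambda^{-1}\log V(n)^2+\lambda|W|^2a_n/4$. Optimizing in $\lambda$ and using \eqref{rec}, we obtain
\begin{equation}\label{step}
m_{n'}\ge m_n-|W|\sqrt{2a_n\log V(n)},\qquad n\le n'\le2n .
\end{equation}

Let $\varkappa<1$ be the probability that two independent bits agree. Given $n_0$, take any $W$ with $|W|=\lceil3\log V(n_0)/\log(1/\varkappa)\rceil$. By \eqref{rec} with $n=0$,
$$1-m_{n_0}\le V(n_0)^2\varkappa^{|W|}\le1/V(n_0).$$
Apply \eqref{step} at the scales $n=2^in_0$. Since $|W|\le C\log V(n)$ at each of them, \eqref{heat} bounds the total loss by $C\sum_i(2^in_0)^{-1/8}$, with $C$ independent of $n_0$. Fix $n_0$, and hence $W$, so that $m_n\ge3/4$ for all $n\ge n_0$. Then \eqref{conc} yields
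$$\Pb(\rho_k(y,y')\le1/2)\le\exp\big(-1/(16|W|^2a_k)\big),\qquad k\ge n_0.$$

For large $k$ and $|h|\ge3k$, the two labelled trees compared in $\rho_k(y,yh)$ depend on disjoint sets of coordinates of $y$. So the same bound applies to $\rho_k(y,yh)$. By \eqref{heat}, this bound is at most $V(k^4)^{-2}$ for large $k$. Sum over $|h|\le k^4$ and use $V(k^4)\ge k^4$.
\end{proof}

We fix this window, and a similar one for $G$. In Lemmas~\ref{appr}--\ref{coc} the two filtrations are assumed isomorphic and are identified as in \S\,\ref{iso}. Primes denote values at a second point $\omega'$.

\begin{lemma}\label{appr}
There are $\F_k$-measurable functions $\zeta_k\to0$ a.s.\ such that $x_k=x'_k$ implies $\rho_k(y_k,y'_k)\le\zeta_k+\zeta'_k$.
\end{lemma}

\begin{proof}
Let $\psi_k(x_k,w_k)$ be a most probable value of $\ell(y_0)$ given $(x_k,w_k)$. By L\'evy's martingale theorem, almost surely it equals $\ell(y_0)$ for all large $k$. Put
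$$\zeta_k=\Pb\big(\psi_k(x_k,w_k)\ne\ell(y_0)\mid\F_k\big).$$
Applying \eqref{rev} to the events that a disagreement occurs at some index $\ge k$, we get $\zeta_k\to0$ a.s. By definition, $\ell(y_k[\Pi_ku])=\psi_k(x_k,u)$ for all but a proportion $\zeta_k$ of the words $u\in S^k$. If $x_k=x'_k$, the automorphism $\Pi'_k\Pi_k^{-1}$ gives the required bound.
\end{proof}

Call $\omega$ {\it $k$-regular} if $y_k$ is $k$-separated, $\zeta_k\le1/4$, and the same two conditions hold with the walks interchanged. This event belongs to $\F_k$. The two lemmas and the Borel--Cantelli lemma immediately give the following statement.

\begin{lemma}\label{pos}
Almost every point is $k$-regular for all large $k$. If $\omega,\omega'$ are $k$-regular, $x_k=x'_k$, and $y'_k=y_kh$ with $|h|\le k^4$, then $|h|<3k$. The same holds with the walks interchanged.
\end{lemma}

Now fix a coincidence $(u,v)$ of length $j$. For $n\ge j$ let $\delta_n$ be the defect of $\Pi_n$ at $(u,v)$. It is $\F_n$-measurable, and $|\delta_n|\le2j$.

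\begin{lemma}\label{bdd}
Almost surely $\delta_n\in B(H,T)$ for all large $n$.
\end{lemma}

\begin{proof}
Let $h\notin B(H,T)$, and let $f$ be harmonic with $|f|\le1$ and $f(h)\ne f(e)$. It suffices to show that a.s.\ $\delta_n=h$ for only finitely many $n$. For $l\ge2$ let $E_l$ be the event that $k$-regularity fails for some $k\ge l$.

Take $n>2j+l$ and an element of $\xi_n$ on which $\delta_n=h$. Choose $w\in S^{n-j}$ uniformly, and let $\omega,\omega'$ be the points of this element corresponding to $uw$ and $vw$. For $k\le n-j$ we have $x_k=x'_k$ and $y'_k=y_kh_k$, where
$$h_{n-j}=h,\qquad h_k=t_{k+1}^{-1}h_{k+1}t'_{k+1}.$$
Suppose that $\omega,\omega'\notin E_l$. Then $|h_k|<3k$ for $l\le k\le n-j$, by downward induction. Indeed, $|h|\le2j<3(n-j)$; and $|h_{k+1}|<3(k+1)$ gives $|h_k|<3k+5\le k^4$, so that Lemma~\ref{pos} applies. In particular, $|h_l|<3l$.

The elements $Y=t_{n-j}\cdots t_{l+1}$ and $Y'=t'_{n-j}\cdots t'_{l+1}$ both have distribution $\nu_{n-j-l}$, and $hY'=Yh_l$. Averaging $f(hY')-f(Y)$ over $w$, we find that on the event $\{\delta_n=h\}$
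\begin{equation}\label{osc}
|f(h)-f(e)|\le\sum_{|a|<3l}\E|f(Ya)-f(Y)|+4r^j\,\Pb(E_l\mid\F_n).
\end{equation}
If $Y_m$ denotes the random walk on $H$, then the bounded martingale $f(Y_m)$ converges. Hence
$$\E|f(Y_ma)-f(Y_m)|\le r^{|a|}\,\E|f(Y_{m+|a|})-f(Y_m)|\to0\quad(m\to\infty).$$
Together with \eqref{rev}, this shows that the right-hand side of \eqref{osc} tends to zero a.s.\ as first $n\to\infty$ and then $l\to\infty$. The left-hand side is a positive constant, and the lemma follows.
\end{proof}

When the Poisson boundary is trivial, Lemma~\ref{bdd} says nothing. In that case we use the martingale defined by a harmonic cocycle, a device familiar from \cite{LP}.

\begin{lemma}\label{coc}
For every harmonic cocycle $b$ on $H$, we have $\sum_{l=j}^n\E\|b(\delta_l)\|^2=o(n)$.
\end{lemma}

\begin{proof}
For large $n$ write $n=k+mj$ with $n^{1/3}\le k<n^{1/3}+j$, and put $n_i=n-ij$. The vectors $M_i=b(t_n\cdots t_{n_i+1})$, $0\le i\le m$, form a martingale for the increasing $\sigma$-fields $\F_{n_i}$, with $M_0=0$. Its increments $\Delta_i=M_{i+1}-M_i$ are bounded, so $\E\|M_m\|^4\le Cn^2$. Let $g_i\in G$ be the value of the block $s_{n_i}\cdots s_{n_{i+1}+1}$, and set
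$$\mathcal A=\F_n\vee\sigma(g_0g_1\cdots g_{m-1}),\qquad Z=M_m-\E(M_m\mid\mathcal A).$$
We estimate $\E\|Z\|^2$ from both sides.

Let $\omega,\omega'$ be conditionally independent copies given $\mathcal A$. Then $x_k=x'_k$ and $y'_k=y_kh$, where $h=(t_n\cdots t_{k+1})^{-1}t'_n\cdots t'_{k+1}$ has length at most $2n\le k^4$. If both points are $k$-regular, Lemma~\ref{pos} gives $\|M_m-M'_m\|=\|b(h)\|\le Ck$. The opposite event has probability $o(1)$. By the fourth moment bound and the Cauchy--Schwarz inequality,
\begin{equation}\label{upper}
2\,\E\|Z\|^2=\E\|M_m-M'_m\|^2\le Ck^2+o(n)=o(n).
\end{equation}

Next put $D_i=\Delta_i-\E(\Delta_i\mid\F_{n_i}\vee\sigma(g_i))$. These are martingale differences, so they are pairwise orthogonal and $\E\langle M_m,D_i\rangle=\E\|D_i\|^2$. The later blocks are independent of $\F_{n_{i+1}}$. Hence $D_i$ has zero conditional mean given $\F_{n_i}\vee\sigma(g_i,\dots,g_{m-1})$, and this $\sigma$-field contains $\mathcal A$. Therefore $\E\langle Z,D_i\rangle=\E\|D_i\|^2$, and Bessel's inequality gives
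\begin{equation}\label{lower}
\sum_{i<m}\E\|D_i\|^2\le\E\|Z\|^2 .
\end{equation}

Given $\F_{n_i}$, the $i$th block equals each of $u,v$ with probability $r^{-j}$. These two words give the same $g_i$, so the corresponding values of $D_i$ differ by a vector of norm $\|b(\delta_{n_i})\|$. Thus $\E\|D_i\|^2\ge\frac12r^{-j}\E\|b(\delta_{n_i})\|^2$. By \eqref{upper} and \eqref{lower}, $\sum_{i<m}\E\|b(\delta_{n-ij})\|^2=o(n)$. Add these estimates for $j$ consecutive values of $n$. Only $O(k)$ bounded terms are omitted.
\end{proof}

\subsection{Recovering the graph and the asymptotic cone}

\begin{proof}[Proof of Theorem~\ref{T1}]
Fix $j$. There are finitely many coincidences of length at most $j$, each with finitely many possible defects. If $h\notin N(H,T)$, then $\Pb(\delta_n=h)\to0$ in Ces\`aro mean, by Lemma~\ref{bdd} or Lemma~\ref{coc}. The same holds with the walks interchanged. Hence for some $n\ge j$ and some $\omega$, the defects of $\Pi_n(\omega)$ at all coincidences of length at most $j$ lie in $N(H,T)$, and those of its inverse lie in $N(G,S)$. Take a limit point of these isomorphisms as $j\to\infty$ and apply Proposition~\ref{rad}.3.
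\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Take $\Pi$ from Theorem~\ref{T1}. The first assertion is Proposition~\ref{exact}.

For the second, let $u,v\in S^n$. The element $[u]^{-1}[v]\in G^+$ is the value of a word of even length $2m\le d([u],[v])+C$. So $u$ and $v$ can be extended by $m$ letters each to a coincidence. Its defect lies in a fixed finite set, whence $d([\Pi u],[\Pi v])\le2m+C$. By symmetry,
\begin{equation}\label{rough}
\big|d([\Pi u],[\Pi v])-d([u],[v])\big|\le C.
\end{equation}
Build words $u_n\in S^{4n}$ by alternately appending two letters $ss^{-1}$ and two letters whose images are $tt^{-1}$. Both $[u_n]$ and $[\Pi u_n]$ are then products of $2n$ generators. The set
$$\big\{([u_n]^{-1}[u],\ [\Pi u_n]^{-1}[\Pi u]):\ u\in S^{4n}\big\}\subset G^+\times H^+$$
contains $(e,e)$, and its projections contain all products of $2n$ generators. By \eqref{rough} it distorts distances by at most $C$; in particular, the two coordinates of each of its points have lengths differing by at most $C$. A pointwise limit point of these sets therefore projects onto $G^+$ and onto $H^+$ and has the same distortion. It gives the required map.
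\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Put $G=\Z^d$. By Proposition~\ref{crit} and Theorem~\ref{T2}, there is an isomorphism of the bipartite Cayley graphs preserving the origin. Its composition $\psi$ with the projection to $\Z^{d'}$ is a Lipschitz harmonic function on the abelian group $\widetilde G$. The differences $\psi(g+\cdot)-\psi$ are bounded and harmonic, hence constant by the Choquet--Deny theorem. So $\psi$ is additive and vanishes on torsion. It descends to a homomorphism $M:\Z^d\to\Z^{d'}$ with $MS=T$. This $M$ is onto, so $d\ge d'$. By symmetry $d=d'$, and then $M$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
We use two theorems of Pansu. The spaces $(G,d/\sqrt n,e)$ converge in the pointed Gromov--Hausdorff sense to $G_\infty$ with a proper geodesic metric \cite{P83}; and quasi-isometric Carnot groups are isomorphic \cite{P89}. We also use the Gaussian estimates of \cite{HS} for the two-step walk on $G^+$. If $D$ is the degree of growth, $n$ is even, and $g\in G^+$, then the $n$-step distribution satisfies
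$$C^{-1}n^{-D/2}e^{-C|g|^2/n}\le\mu_n(g)\le Cn^{-D/2}e^{-|g|^2/(Cn)},$$
the lower bound being valid for $|g|\le n/C$. Consequently, the rescaled measures $\mu_n$ are tight and their limit points have full support in $G_\infty$. Moreover, there is $c>0$ such that, for large even $n$, two $n$-step walks started at points of $G^+$ at distance at most $2\sqrt n$ can be coupled to have the same endpoint with probability at least $c$. The same holds in $H$.

Let $n$ be large and even, and put $k=\lceil n^{1/3}\rceil$. Choose an element of $\xi_{2n+k}$ in which the proportion of $k$-regular points is $1-o(1)$, and let $\Pi$ be its tree isomorphism. Regularity depends only on the prefix of length $2n$, so we may speak of regular words in $S^{2n}$. Since $4n\le k^4$, Lemma~\ref{pos} shows that the defect at a coincidence of two regular words has length less than $3k$. The analogous statement holds for $\Pi^{-1}$.

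For uniform $u\in S^n$, consider the distribution of $([u],[\Pi u])$, rescaled by $\sqrt n$. Along a subsequence it converges to a probability measure on $G_\infty\times H_\infty$. The support $\Sigma$ of this measure has dense projections to both factors. We show that $\Sigma$ defines a quasi-isometry.

Choose $L$ such that $\nu_n\{|h|>L\sqrt n\}\le c/5$ for all even $n$. Let $(a,z),(a',z')\in\Sigma$ and $d(a,a')\le1$. A proportion bounded away from zero of the words $u\in S^n$ give rescaled pairs within $1/4$ of $(a,z)$ in each coordinate. For large $n$ we can therefore choose such a word $u$ for which at most a proportion $c/5$ of the extensions $uw\in S^{2n}$ are irregular. Choose $u'$ similarly for $(a',z')$. Then $d([u],[u'])\le2\sqrt n$. Couple uniform words $w,w'\in S^n$ so that $[uw]=[u'w']$ with probability at least $c$. With probability at least $c/5$ this equality holds, both words are regular, and $[\Pi^uw]$, $[\Pi^{u'}w']$ have length at most $L\sqrt n$. Hence $d([\Pi u],[\Pi u'])\le2L\sqrt n+3k$, and in the limit $d(z,z')\le2L+1$.

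Subdividing a geodesic and using the density of the projection of $\Sigma$, we obtain
$$d(z,z')\le(2L+1)\big(2d(a,a')+1\big)\quad\text{for all }(a,z),(a',z')\in\Sigma .$$
The reverse estimate follows by symmetry. So $G_\infty$ and $H_\infty$ are quasi-isometric, and hence isomorphic.
\end{proof}

\subsection{Proofs of the classification theorems}

The proof of Theorem~\ref{T4} multiplies the scenery by means of a paradoxical decomposition. It is in the spirit of the Ornstein--Weiss example for the free group \cite{OW}, with the past of the walk supplying a direction at infinity.

\begin{proof}[Proof of Theorem~\ref{T4}]
For nonamenable $G$ the hypothesis holds because $B(G,S)$ is amenable. Put $\gamma_n=s_1^{-1}\cdots s_n^{-1}$, so that $x_n=x_0\gamma_n$. Let $(\partial,\lambda)$ be the Poisson boundary of the random walk $\gamma_n$ (see \cite{KV}), and let $\beta_0\in\partial$ be its boundary point. Then $\beta_n=\gamma_n^{-1}\beta_0$ is a function of $s_{n+1},s_{n+2},\dots$. The action of $G$ on $\partial$ is nonsingular and ergodic, and $\lambda(\gamma_n^{-1}E)\to1_E(\beta_0)$ a.s.\ for each measurable $E$. If $\lambda'\ll\lambda$ were an invariant probability measure, we would get $\lambda'(E)=\lambda'(\gamma_n^{-1}E)\to1_E(\beta_0)$. This is impossible when $0<\lambda(E)<1$, and such a set $E$ exists by hypothesis.

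By Hopf's comparison theory (see \cite{HO}), the space of an ergodic nonsingular action with no equivalent invariant probability measure splits into countably infinitely many sets, each countably equidecomposable with the whole space. Thus, on an invariant set of full measure, there are measurable maps $c:\partial\to G$ and $i:\partial\to\N$ such that $\beta\mapsto(c(\beta)^{-1}\beta,i(\beta))$ is a bijection $\partial\to\partial\times\N$. Define
$$\kappa_\beta:G\to G\times\N,\qquad\kappa_\beta(g)=\big(g\,c(g^{-1}\beta),\ i(g^{-1}\beta)\big).$$
This is a bijection. Indeed, the only preimage of $(g',i')$ is $g'c(\beta')^{-1}$, where $\beta'$ is the point sent to $(g'^{-1}\beta,i')$. Also $\kappa_{a\beta}(ag)=a\kappa_\beta(g)$ for $a\in G$.

Consequently, $\Theta_\beta x=x\circ\kappa_\beta^{-1}$ is an isomorphism of measure spaces $A^G\to(A^{\N})^G$, and $(\Theta_\beta x)a=\Theta_{a^{-1}\beta}(xa)$. The isomorphism that keeps the steps and replaces $x_0$ by $\Theta_{\beta_0}x_0$ therefore replaces $x_n$ by $\Theta_{\beta_n}x_n$. It carries $\Xi(G,S,p)$ to $\Xi(G,S,p^{\N})$. Finally, $(A,p)^{\N}$ is an atomless Lebesgue space for every $p$.
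\end{proof}

\begin{proof}[Proof of Theorem~\ref{T5}]
Finite subgroups and normal subgroups are commensurated. Hence both groups are nonamenable and torsion-free and have trivial center. Sufficiency follows from Theorem~\ref{T4} and Proposition~\ref{even}.

Suppose that the filtrations are isomorphic. Let $\I$ be the set of graph isomorphisms $\alpha:\Gamma(G,S)\to\Gamma(H,T)$ with $\alpha(e)=e$. It is finite, and we regard its elements also as tree isomorphisms. The group $\widetilde G$ acts on $\I$ on the right by $\alpha^g(g')=\alpha(g)^{-1}\alpha(gg')$, in agreement with the notation $\Pi^u$. We will find a point of $\I$ fixed by $G^+$.

By Proposition~\ref{rad}.1, the subgroups $B(G,S)^\circ$ and $B(H,T)^\circ$ are trivial. By Lemma~\ref{bdd} and Propositions~\ref{rad}.3 and~\ref{exact}, almost surely every limit point of the sequence $\Pi_n$ belongs to $\I$. Choose $j$ so that the elements of $\I$ are distinguished by their restrictions to $S^j$. Almost surely, for all large $n$, the map $\Pi_n$ agrees on $S^{j+1}$ with a unique $\alpha_n\in\I$. Where there is no such element, let $\alpha_n$ be a fixed point of the set $\I$, chosen arbitrarily. Then $\alpha_n$ is $\F_n$-measurable, and by \eqref{cons}
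\begin{equation}\label{eventual}
\alpha_{n-1}=\alpha_n^{s_n}\quad\text{for all large }n,\text{ a.s.}
\end{equation}

Thus $\alpha_n^{w_n}$ stabilizes at a random element $\alpha_\infty$ of $\I$. Take $m$ so large that each of the following has probability at least $0.95$: equality \eqref{eventual} holds for all $n>m$; and $\alpha_\infty$ agrees with a suitable function of $(x_m,w_m)$. Then $\alpha_m$ agrees with a function of $(x_m,w_m)$ with probability at least $0.9$. Since $w_m$ is independent of $(x_m,\alpha_m)$, we may freeze its value. This gives a measurable $\eta:X\to\I$ with $\Pb(\alpha_m=\eta(x_m))\ge0.9$.

Give $X\times\I$ the product of $p^G$ and counting measure. Let $\Phi$ be the indicator of the graph of $\eta$, and let $Q$ be the operator $Q\varphi(x,\alpha)=r^{-1}\sum_s\varphi(xs,\alpha^s)$. Since $s_n,\dots,s_{m+1}$ are independent of $\F_n$, our choice of $m$ gives
\begin{equation}\label{big}
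\E\,(Q^{n-m}\Phi)(x_n,\alpha_n)\ge0.85,\qquad n>m.
\end{equation}
The operator $Q$ is a self-adjoint contraction of $L^2$, so $Q^{2l}\Phi$ converges to the projection $\bar\Phi$ of $\Phi$ on the $G^+$-invariant functions. A subgroup of finite index in $G^+$ acts trivially on $\I$ and ergodically on $X$. Hence for each $G^+$-orbit $O\subset\I$, the function $\bar\Phi$ is constant on $X\times O$, with value at most $1/|O|$. The distribution of $(x_n,\alpha_n)$ has density at most $1$, so \eqref{big} implies $\max\bar\Phi\ge0.85$. Some orbit therefore consists of a single point $\alpha$.

For this point, $\alpha(gg')=\alpha(g)\alpha(g')$ whenever $g\in G^+$ and $g'\in\widetilde G$. The restrictions $\theta=\alpha|_{G^+}$ and $\sigma=\alpha|_S$ form an even isomorphism.

Finally, suppose that both generating sets satisfy odd relations, so that $G^+=G$ and $H^+=H$. The element $c=\theta(s)^{-1}\sigma(s)$ does not depend on $s$, and $T=\theta(S)c$. Since $TT^{-1}=T^{-1}T$, conjugation by $c$ preserves the finite set $\theta(S)\theta(S)$, which generates $H$. So a positive power of $c$ is central. Hence $c=e$ and $T=\theta(S)$.
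\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
These groups are linear and torsion-free, and by the Borel density theorem they have no nontrivial amenable normal subgroups. So the first hypothesis follows from \cite[Theorem 1.4]{BFS}.

Let $L$ be the group of automorphisms of $\Gamma(G,S)$ that preserve its two parts. It is a totally disconnected locally compact group containing $G^+$ as a cocompact lattice. By the theorems of \cite[\S\,1.3]{BFS} on lattices in Lie groups and on surface groups, a second countable locally compact group containing $G^+$ as a lattice is, up to open subgroups of finite index and compact normal subgroups, either discrete or a connected semisimple Lie group. For $L$ only the first case is possible, so $L$ has a compact open normal subgroup $K$.

The orbits of $K$ are finite and are permuted by $G^+$. The stabilizer in $G^+$ of such an orbit acts simply transitively on it. It is therefore finite, and hence trivial. Thus $K$ is trivial, $L$ is discrete, and the vertex stabilizers are finite.
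\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3}]
If the filtrations are isomorphic, then by Theorem~\ref{T2} the connected graph $\Gamma(G,S)$ covers the $2k$-regular tree, and so is isomorphic to it. Conversely, suppose that $\Gamma(G,S)$ is this tree. The group $G^+$ acts freely on it, and the quotient consists of two vertices joined by $2k$ edges. So for a fixed $s_0\in S$ the elements $ss_0^{-1}$, $s\ne s_0$, form a free basis of $G^+$. The same holds for $H^+$. Hence $G$ is nonamenable and the two pairs are evenly isomorphic. Apply Theorem~\ref{T4} and Proposition~\ref{even}.
\end{proof}

\end{document}
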